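# Counting graphs with given degrees at every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a single asymptotic formula for the number of simple graphs with a given degree sequence. It holds from bounded average degree up to dense graphs, and it allows degrees of widely different orders. The number is the Bethe approximation times an explicit determinantal factor, with relative error $O(\Delta/M)$, where $\Delta$ is the maximum degree and $M$ is the degree sum. In particular, the formula covers power laws with every exponent greater than 2. We also count factors of host graphs and determine the local structure of the corresponding uniform random graphs.

## 1. Introduction

Let $d=(d_1,\dots,d_n)$ be positive integers with even sum $M$ and maximum $\Delta$. Let $D_k$ be the sum of the $k$ largest degrees, and let $g(d)$ be the number of simple graphs with degree sequence $d$.

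The configuration model with degrees $d$ is simple with probability $g(d)\prod_a d_a!/(M-1)!!$, and it is uniform when conditioned to be simple. Ráth and Szakács [RS] showed that in the dense regime its edge multiplicities are asymptotically independent Poisson variables with means $d_ad_b/M$. For dense or heavy-tailed degrees, however, simplicity is very unlikely, and conditioning on it changes the model. The basic problems are then to find $g(d)$ asymptotically and to describe the uniform simple graph.

### 1.1 Previous results

Formulas for $g(d)$ with relative error $o(1)$ are known in the following ranges.

* **Small degrees.** After Bender and Canfield [BC] and Bollobás [Bo], McKay and Wormald [MW91] reached $\Delta=o(M^{1/3})$.
* **Heavy tails.** Gao and Wormald [GW] treated sparse sequences under a hypothesis that forces $\Delta=o(M^{3/5})$ and $D_\Delta=o(M)$. It covers independently sampled power-law degrees with exponent $\gamma>1+\sqrt3$. It covers $\gamma>5/2$ if the tail is cut off at order $n^{1/\gamma}$.
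* **Nearly regular degrees.** McKay and Wormald [MW90] treated the dense case. Liebenau and Wormald [LW] treated the intermediate densities.
* **Degrees of one order.** Barvinok and Hartigan [BH] treated dense sequences whose maximum-entropy edge probabilities are bounded away from 0 and 1. Isaev and McKay [IM] reached average degree $n^\sigma$ for any fixed $\sigma>0$, assuming that all the edge odds are within a constant factor of each other. They also count factors of dense host graphs, to any polynomial precision.

For arbitrary sequences, Mehrdad [Me] determines $\log g(d)$ up to $O(n\log n\log(2+M/n))$. Graph limits of the uniform model were found by Chatterjee, Diaconis and Sly [CDS] in the dense case and by Mehrdad at lower densities. Asymptotic edge probabilities are known when $D_\Delta=o(M)$ [GO, LMT] and in the range of [IM].

### 1.2 Results

Let $H$ be a loopless multigraph on $[n]$ with edge set $E$. Write $\partial a$ for the set of edges at $a$, and write $e=ab$ if $e$ has ends $a,b$. A *$d$-factor* is a set of edges with degree $d_a$ at every $a$. A *fractional $d$-factor* is a vector $p\in[0,1]^E$ with $\sum_{e\in\partial a}p_e=d_a$ for all $a$. It is *interior* if $p\in(0,1)^E$. Put
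$$q_e=1-p_e,\quad v_e=p_eq_e,\quad s_a=\sum_{e\in\partial a}v_e,\quad p_{ab}=\sum_{e=ab}p_e,\quad v_{ab}=\sum_{e=ab}v_e .$$

For interior $p$, let $\mu_a$ be the maximum-entropy law on $d_a$-subsets of $\partial a$ that includes each $e$ with probability $p_e$. It is the unique law with these marginals of the form $\mu_a(S)\propto\prod_{e\in S}\lambda_{a,e}$. The positive weights $\lambda_{a,e}$ are unique up to scale and depend smoothly on $p$. These are standard facts about exponential families; see [CDL]. Define the *Bethe entropy* and an $n\times n$ matrix by
$$\mathcal B(p)=\sum_a\operatorname{Ent}(\mu_a)+\sum_e(p_e\log p_e+q_e\log q_e),\qquad N_{ab}=\frac{v_{ab}}{\sqrt{s_as_b}},$$
where Ent is Shannon entropy. In our setting $\mathcal B$ is strictly concave.

**Theorem 1.** For every $\varepsilon\in(0,1)$ there is $c>0$ with the following property. Suppose that $d_1\ge\dots\ge d_n\ge1$, that $M$ is even, that $\Delta\le cM/\log M$, and that
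$$(1+\varepsilon)D_k\le k(k-1)+\sum_{i>k}\min(d_i,k)\qquad(1\le k\le n),\tag{1}$$
$$D_\Delta\le(1-\varepsilon)M.\tag{2}$$
Then $\mathcal B$ has a unique maximizer $p$ among the interior fractional $d$-factors of the complete graph, and
$$g(d)=\Big(2+O_\varepsilon\Big(\frac\Delta M\Big)\Big)\,\frac{\exp\big(\mathcal B(p)-\frac14\operatorname{tr}N^2\big)}{\sqrt{\det(I+N)}}.\tag{3}$$

Condition (1) is the Erdős–Gallai condition with slack. Some slack is needed, since equality in an Erdős–Gallai inequality leaves no interior fractional factor.

**Corollary 2.** If $D_\Delta=o(M)$ and $\Delta=o(M/\log M)$, then
$$g(d)\sim\sqrt2\,e^{1/4}\exp\big(\max_p\mathcal B(p)\big).$$
This applies whenever $\Delta=o(n)$ and $d_i\le C\frac Mn(n/i)^{1/(\gamma-1)}$ for all $i$, with $C$ and $\gamma>2$ fixed.

Theorem 1 follows from a result for general hosts. Call a fractional $d$-factor *$K$-admissible* if, for all vertices $a,b$, including $a=b$,
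$$p_{ab}\le K\frac{d_ad_b}M,\tag{A1}$$
$$\sum_l\min\Big(\frac{v_{al}}{d_a},\frac{v_{bl}}{d_b}\Big)\ge\frac1K.\tag{A2}$$
We show in Section 8 that the hypotheses of Theorem 1 provide such a factor, with $K$ depending only on $\varepsilon$.

**Theorem 3.** For every $K$ there is $c>0$ with the following property. Let $H$ be a simple graph with a $K$-admissible fractional $d$-factor, where $M$ is even and $\Delta\le cM/\log M$.

**(a)** The function $\mathcal B$ has a unique maximizer $p$ among the interior fractional $d$-factors of $H$. The number of $d$-factors of $H$ is the right side of (3), with error $O_K(\Delta/M)$.

**(b)** There is a unique fractional $d$-factor $p^\beta$ whose odds have the form $p^\beta_e/(1-p^\beta_e)=x_ax_b$ for $e=ab$ (the $\beta$-model). Let $G$ be a uniformly random $d$-factor. If $Y\subseteq F\subseteq E$ and $|F|=k\le\log M$, then
$$\mathbb P(G\cap F=Y)=e^{O_K(k^2\Delta/M)}\prod_a\frac{(d_a)_{\deg_Y(a)}}{d_a^{\deg_Y(a)}}\prod_{e\in Y}p^\beta_e\prod_{e\in F\setminus Y}(1-p^\beta_e),$$
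where $(d)_j$ is a falling factorial. Moreover, $\mathbb P(e\in G)=p_e(1+O_K(1/M))$ for every edge $e$.

Part (b) is a simple-graph counterpart of the Ráth–Szakács theorem. It holds at every density and has no exceptional vertices or pairs.

**Example.** Let $H$ be $r$-regular with adjacency matrix $A_H$, and suppose that any two vertices have at least $\varepsilon n$ common neighbours. For every $1\le m\le r-1$ with $mn$ even, and $\rho=m/r$, the number of $m$-regular spanning subgraphs is
$$\big(2+O_\varepsilon(1/n)\big)\binom rm^{n}\big(\rho^\rho(1-\rho)^{1-\rho}\big)^{nr/2}\,\frac{e^{-n/(4r)}}{\sqrt{\det(I+A_H/r)}}$$
as $n\to\infty$. Indeed, by complementation in $H$ we may assume $\rho\le1/2$. Then $p\equiv\rho$ is admissible and is a stationary point of $\mathcal B$. The complete graph gives the known formula for regular graphs, for all degrees at once.

**What is new.** Up to complementation, Theorem 3 covers the ranges of all the asymptotic formulas for $g(d)$ listed in Section 1.1. The sparse ranges fall under Corollary 2. In the other ranges there is a fractional factor whose entries are of one order and bounded away from 1, and such a factor is admissible.

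The theorem needs neither a growing average degree nor comparable degrees. It gives asymptotic enumeration for the whole power-law range $2<\gamma<3$. It also applies to sequences of any density whose degrees have many different orders, such as those of dense graphs with linearly many vertices of bounded degree.

Within its own range, [IM] gives higher precision and allows hosts with weaker expansion. We do not treat bipartite hosts.

### 1.3 Method

We write down an explicit approximation to the joint law of a few edges and check that it almost satisfies two exact linear identities. A coupling argument shows that any such approximate solution is close to the truth. This gives edge probabilities with relative error $O(\Delta/M^2)$. That is accurate enough to integrate along a path of weighted models, passing through Poisson multigraphs and ending at the perfect matchings of a complete graph.

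Enumeration through the contraction of exact recursions is an idea of Liebenau and Wormald [LW]. Our coupling is related to that of Chen and Gu [CG] for $b$-matchings. The form of (3) is suggested by the loop series of Chertkov and Chernyak [CC]. For permanents, concavity of the Bethe entropy is due to Vontobel [Vo], and a determinantal asymptotic formula is due to McCullagh [Mc]. Lemma 5 is a nonasymptotic version of an estimate of Hájek [Ha]. The proofs use no earlier enumeration theorem.

## 2. The law at one vertex

Let $X$ be a finite set with weights $\lambda_e>0$, and let $\mathsf e_k(X)$ be the $k$th elementary symmetric polynomial in these weights. The *conditional Poisson law of size $k$* gives a $k$-set $S$ probability $\prod_{e\in S}\lambda_e/\mathsf e_k(X)$. Write $x_e$ for the indicator that $e\in S$. All constants in this section are absolute.

For $0\le k\le|X|$ put
$$\gamma_k=1-\frac{\mathsf e_{k-1}\mathsf e_{k+1}}{\mathsf e_k^2},\qquad u_k=\frac1{\gamma_k}.$$
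Newton's inequalities give $0<\gamma_k\le1$. For other $k$ put $\gamma_k=u_k=1$.

**Lemma 4.** (a) We have $|u_{k+1}(X)-u_k(X)|\le1$ for all $k$.

(b) Let $X'$ be obtained by adding an element $f$ to $X$, and let $p$ be the probability that a sample of size $k$ from $X'$ contains $f$. Then $|u_k(X')-u_k(X)|\le16p$.

*Proof.* Primes refer to $X'$, and $q=1-p$. From $\mathsf e'_k=\mathsf e_k+\lambda_f\mathsf e_{k-1}$ we obtain
$$1-\gamma'_k=(1-p\gamma_{k-1})(1-q\gamma_k).\tag{4}$$

We prove (a) by induction on $|X|$, the empty case being trivial. Fix $0\le k\le|X|$. Put $u=u_k$, and let $P$ be the inclusion probability of $f$ at size $k+1$. Using $u_{k+1}\le u+1$ in (4) gives
$$u'_{k+1}\le u+1-\frac{(u+1)P^2}{u+P^2}.$$
If $u=1$, this is at most $u_k'+1$. If $u>1$, then $0<p,P<1$, and using $u_{k-1}\ge u-1$ in (4) gives
$$u'_k\ge u-\frac{up^2}{u-1+p^2}.$$
Put $z=q/p$ and $z'=(1-P)/P$. Then $z'=z(1-1/u)$, so
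$$\frac{(u+1)P^2}{u+P^2}=\frac1{1+\frac u{u+1}z'(z'+2)}\ge\frac1{1+z'(z+2)}=\frac{up^2}{u-1+p^2}.$$
Hence $u'_{k+1}\le u'_k+1$. Inverting all weights reverses the sequence $(u'_k)$, which gives the opposite inequality.

For (b), part (a) gives $|\gamma_{k-1}-\gamma_k|\le\gamma_{k-1}\gamma_k$ and $\gamma_k/2\le\gamma_{k-1}\le2\gamma_k$. So (4) implies $|\gamma'_k-\gamma_k|\le4p\gamma_k^2$ and $\gamma'_k\ge\max(p\gamma_{k-1},q\gamma_k)\ge\gamma_k/4$. ∎

For the rest of this section, $\mu$ is a conditional Poisson law of size $m$, where $0<m<|X|$. Its marginals are $p_e$, and $s=\sum_e v_e$. We assume that
$$\max_ep_e\le\xi s,$$
where $\xi$ is sufficiently small.

**Lemma 5.** For $e\ne f$,
$$\chi_{ef}:=-\operatorname{Cov}_\mu(x_e,x_f)=\frac{v_ev_f}s(1+O(\xi)).$$
The weights can be scaled so that $\lambda_e=(p_e/q_e)(1+O(\xi))$ for all $e$. Even without the assumption on $\xi$, we have $\chi_{ef}>0$ and $\sum_{f\neq e}\chi_{ef}=v_e$.

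*Proof.* The last identity holds because the sample size is fixed. Put $\pi_{ij}=\mu(x_e=i,x_f=j)$ and $Y=X\setminus\{e,f\}$. Then
$$\chi_{ef}=\pi_{10}\pi_{01}-\pi_{00}\pi_{11}=\pi_{10}\pi_{01}\gamma_{m-1}(Y)>0.$$
Also $\pi_{10}=p_eq_f+\chi_{ef}$ and $\pi_{01}=q_ep_f+\chi_{ef}$. Therefore
$$t_f:=\frac{v_ev_f}{\chi_{ef}}=u_{m-1}(Y)-p_eq_f-q_ep_f-\chi_{ef}.$$
We have $\chi_{ef}\le p_ep_f$ and $\mu(x_f=1\mid x_e=1)\le p_f$. Lemma 4(b) thus gives
$$t_f=u_{m-1}(X\setminus\{e\})+O(\xi s).$$
Since $\sum_{f\ne e}v_f/t_f=1$, the number $s-v_e$ lies between the smallest and the largest $t_f$. Hence $t_f=s(1+O(\xi))$. Finally,
$$\frac{\lambda_e}{\lambda_f}=\frac{\pi_{10}}{\pi_{01}}=\frac{p_eq_f}{q_ep_f}\cdot\frac{1+q_ep_f/t_f}{1+p_eq_f/t_f}.\qquad∎$$

**Lemma 6.** Prescribe values $x_f\in\{0,1\}$ on a set $F$ of $k$ elements. Put
$$r=m-\sum_{f\in F}x_f,\qquad y=\sum_{f\in F}(x_f-p_f).$$
If $r\ge0$ and $k\xi$ is sufficiently small, these values have positive probability. The conditional marginals $\alpha_e$, for $e\notin F$, satisfy
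$$\alpha_e=\frac rm\,p_e(1+O(k\xi)),\qquad1-\alpha_e=q_e(1+O(k\xi)),\tag{5}$$
$$\alpha_e=p_e-\frac{v_e}s\big(y+O(k^2\xi)\big).\tag{6}$$

*Proof.* First let $r\ge1$, and impose the values one at a time. The current law is conditional Poisson, of some size $m'$. Suppose that its marginals $\alpha_e$ lie in $(0,1)$ and that $\max_e\alpha_e\le2\xi s'$, where $s'=\sum_e\alpha_e(1-\alpha_e)$. By Lemma 5, imposing $x_f$ changes $\alpha_e$ to
$$\alpha'_e=\alpha_e-\alpha_e(1-\alpha_e)z(1+O(\xi)),\qquad z=\frac{x_f-\alpha_f}{s'}.\tag{7}$$

If $x_f=0$, then $|z|\le2\xi$. If $x_f=1$, then $m'\ge2$, and this forces $s'\ge3/2$. Indeed, either all $\alpha_e\le1/4$ and $s'\ge3m'/4$, or $s'\ge1/(8\xi)$. In all cases $|z|\le2/3$ and $\alpha_e|z|\le2\xi$. Thus
$$\alpha'_e=\alpha_e(1-z)(1+O(\xi)),\qquad1-\alpha'_e=(1-\alpha_e)(1+O(\xi)).$$
Summing over $e\ne f$ shows that $m'$ and $s'$ are each multiplied by $(1-z)(1+O(\xi))$. So each of $\alpha_e/m'$, $\alpha_e/s'$ and $1-\alpha_e$ changes by a factor $1+O(\xi)$.

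The induction therefore continues for $k$ steps and proves (5). It also shows that the increment in (7) is $-(v_e/s)(x_f-p_f+O(k\xi))$. Summing the increments gives (6).

If $r=0$, the values determine the sample, and $\alpha_e=0$. Now $m\le k$, so $\max_e p_e\le\xi m\le k\xi$. Hence $q_e=1+O(k\xi)$, and both $y$ and $s$ equal $m(1+O(k\xi))$. This gives (5) and (6). ∎

Scale the weights as in Lemma 5. Suppose that two prescriptions on $F$ leave sizes $r$ and $r-1\ge0$, with conditional marginals $\alpha$ and $\tilde\alpha$. For any $e\notin F$, (5) gives
$$\frac{\mathsf e_r(X\setminus F)}{\mathsf e_{r-1}(X\setminus F)}=\frac{\lambda_e(1-\tilde\alpha_e)}{\alpha_e}=\frac mr(1+O(k\xi)).\tag{8}$$

## 3. Admissible factors and a weighted theorem

Put $\eta=\Delta/M$, so that $\eta\ge1/M$. In Sections 3–7, the positive constants $c,C$ and all implicit constants depend only on $K$. We assume that $\eta\log M$ is sufficiently small, which forces $M$ to be large. The *volume* of a vertex set $U$ is $d(U)=\sum_{a\in U}d_a$.

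Let $p$ be $K$-admissible. Then
$$d_a/K\le s_a\le d_a,\qquad p_{ab}\le K\eta d_a\le K^2\eta s_a.\tag{9}$$
Define $\mathsf S=\operatorname{diag}(s_a)$, $\mathsf V=(v_{ab})$ and $\mathsf Q=\mathsf S+\mathsf V$.

**Lemma 7.** (a) The matrix $N$ has a simple eigenvalue 1. Its other eigenvalues have modulus at most $1-1/K$.

(b) If $|(\mathsf Qu)_a|\le td_a$ for all $a$, then $\|u\|_\infty=O(t)$.

(c) For all vertex sets $A,B$,
$$\sum_{i,j}v_{ij}|1_A(i)-1_B(j)|\ge\frac1{2K^2}\min\{d(A)+d(B),\ 2M-d(A)-d(B)\}.$$

*Proof.* The stochastic matrix $\mathsf T=\mathsf S^{-1}\mathsf V$ is similar to $N$. By (A2), any two of its rows overlap in mass at least $1/K$. So it contracts $\operatorname{osc}u=\max u-\min u$ by a factor $1-1/K$. This proves (a).

For (b), write $u+\mathsf Tu=f$, where $\|f\|_\infty\le Kt$. The contraction gives $\operatorname{osc}u\le2K\|f\|_\infty$. Now use $2u=f+(u-\mathsf Tu)$.

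For (c), consider the graph on nodes $i^+,i^-$ in which $i^+j^-$ has weight $v_{ij}$. The eigenvalues of its random walk are those of $\mathsf T$ and their negatives. Its spectral gap is therefore at least $1/K$. Apply the Poincaré inequality to the indicator of $A^+\cup B^-$, and use (9). ∎

Now let $p$ also be interior. By (9), Section 2 applies to each $\mu_a$ with $\xi=K^2\eta$. Scale its weights so that $\sum_{e\in\partial a}\log(\lambda_{a,e}q_e/p_e)=0$. Define
$$\Lambda(p)=\sum_G\frac{\prod_a\mu_a(G\cap\partial a)}{\prod_{e\in G}p_e\prod_{e\notin G}q_e},\tag{10}$$
where the sum is over $d$-factors. The summand is proportional to $w(G)=\prod_{e\in G}w_e$, where, by Lemma 5,
$$w_e=\lambda_{a,e}\lambda_{b,e}\frac{q_e}{p_e}=\frac{p_e}{q_e}(1+O(\eta))\qquad(e=ab).\tag{11}$$
Finally, put
$$\mathcal C(p)=-\frac12\log\det(I+N)-\frac12\sum_{e=ab\in E}\frac{v_e^2}{s_as_b}.$$
For a simple graph the last term is $-\frac14\operatorname{tr}N^2$.

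**Theorem 8.** Let $p$ be an interior $K$-admissible fractional $d$-factor of a loopless multigraph. If $M$ is even and $\eta\log M$ is sufficiently small, then
$$\log\Lambda(p)=\log2+\mathcal C(p)+O(\eta).$$

The proof occupies Sections 4–6. Put $L=\lceil C_0\log M\rceil$, where $C_0=C_0(K)\ge4$ will be chosen in Section 5.2. The constants obtained before that choice do not depend on $C_0$. They require only that $L\eta$ and $L^4/M$ be sufficiently small in terms of $K$, which we ensure afterwards.

## 4. Comparing nearby degree sequences

Fix $F\subseteq E$ with $|F|\le L$. For an integer vector $0\le r\le d$, let $Z_F(r)$ be the sum of $w(G)$ over all $G\subseteq E\setminus F$ with degrees $r$. Put
$$\hat Z(r)=Z_F(r)\prod_a\frac{r_a!}{d_a^{r_a}}.$$
Both quantities are zero if $r$ has a negative entry. Write $1_a$ for a unit vector, and set $\beta=1/(30K^2)$ and $\theta=\beta/(40K^2)$.

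**Lemma 9.** Suppose that $r\ge0$, that $r'=r+1_a+1_b\le d$, and that $\|d-r\|_1\le\theta M$. The case $a=b$ is allowed. Then $\hat Z(r)\le C\hat Z(r')$.

*Proof.* Fix $G$ counted by $Z_F(r)$. Call the edges outside $F\cup G$ *addable* and the edges of $G$ *removable*. Let $A_{ij}$ be the sum of $p_e$ over addable edges $e=ij$. Let $R_{ij}$ be the sum of $q_e$ over removable edges $e=ij$. The row sums $A_i,R_i$ are at most $d_i$. With $f_i=\sum_{e\in F\cap\partial i}p_e\le KL\eta d_i$, we have
$$A_i-R_i=d_i-r_i-f_i,\qquad A_i+R_i\ge s_i-f_i,\qquad\text{so}\quad A_i\ge\frac{d_i}{3K}.\tag{12}$$

*Step 1: an expanding network.* Take nodes $i^+,i^-$, each of volume $d_i$. Give the arc $i^+\to j^-$ capacity $A_{ij}$ and the arc $j^-\to i^+$ capacity $R_{ij}$.

For a node set $U$, let $m_U$ be the smaller of the volumes of $U$ and $U^c$. By Lemma 7(c), the capacities leaving and entering $U$ sum to at least $m_U/(2K^2)-2L$. By (12), they differ by at most $2\theta M+4L$. Hence
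$$\operatorname{cap}(U\to U^c)\ge8\theta M\qquad\text{if }m_U\ge\beta M.\tag{13}$$

By (12) and (A1), the vertices $l$ with $A_{al}\ge d_ad_l/(6KM)$ have volume at least $5\beta M$. The same holds for $b$. Since $\eta$ is small, we can choose disjoint subsets $X_a,X_b$ of these two sets that avoid $a,b$ and each have volume at least $2\beta M$.

Put $U_0=X_a^-$. Form $U_{t+1}$ by adding every node, other than $a^\pm,b^\pm$, that receives from $U_t$ a capacity of at least $\theta$ times its volume. The nodes of $U_t^c$ that are not added receive at most $2\theta M+4\Delta$ in total. No node receives more than its volume. So, by (13), the volume of $U_t$ grows by at least $\theta M$ as long as its complement has volume at least $\beta M$.

For $T=\lceil2/\theta\rceil$, the vertices $l\in X_b$ with $l^+\in U_T$ therefore have volume at least $\beta M$. The *level* of a node is the first $t$ for which it lies in $U_t$.

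*Step 2: many alternating trails.* Build a walk $b,i_1,\dots,i_{2t},a$ as follows.

1. Take an addable edge from $b$ to some $l\in X_b$ with $l^+\in U_T$, and move to $l^+$.
2. From $i^+$, take a removable edge to a node $j^-$ of lower level.
3. From $j^-\notin U_0$, take an addable edge to a node $i^+$ of lower level whose vertex $i$ has not been visited.
4. From $j^-\in U_0$, finish with an addable edge to $a$.

Then $1\le t\le T$. All edges of the walk are distinct. Indeed, each edge chosen in rule 2 or 3 has an endpoint $i$ that meets no earlier edge of the same type. The first and last edges are the only ones meeting $\{a,b\}$, and they differ because $X_a\cap X_b=\emptyset$.

Give such a trail $\Gamma$ the weight
$$W_G(\Gamma)=\frac{\prod_{\text{addable }e\in\Gamma}p_e\prod_{\text{removable }e\in\Gamma}q_e}{d_{i_1}\cdots d_{i_{2t}}}.$$
The choices in rule 1 have total weight at least $cd_b$. After division by the degree of the current vertex, the choices in rules 2, 3 and 4 have total weights at least $\theta$, $\theta-(T+1)K\eta$ and $cd_a/M$, respectively. Thus
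$$\sum_\Gamma W_G(\Gamma)\ge c\,d_ad_b/M.\tag{14}$$

*Step 3: counting backwards.* The graph $G'=G\triangle\Gamma$ has degrees $r'$. By (11),
$$w(G)W_G(\Gamma)\le Cw(G')\prod_{\text{removed }e=ij}\frac{p_e}{d_id_j}.$$
Given $G'$ and $t$, there are at most $r'_ar'_bM^{t-1}$ choices for the oriented added edges. These determine the vertices of $\Gamma$. By (A1), summing over each of the $t$ removed edges contributes a factor at most $K/M$. Together with (14), this gives
$$d_ad_bZ_F(r)\le Cr'_ar'_bZ_F(r').$$
This is the claim. When $a=b$, use $r_a'^2\le2r_a'(r'_a-1)$. ∎

**Lemma 10.** On the set of integer vectors $0\le r\le d$ with even sum and $\|d-r\|_1\le2L$, the function $\hat Z$ is positive. Moreover, $\hat Z(r)\le C\hat Z(r')$ for any two such vectors with $\|r-r'\|_1\le2$.

*Proof.* Suppose that $\|d-r\|_1\le3L$. Every $G$ counted by $Z_F(r)$ has $R_a\ge cr_a$. For $d_a\ge18KL$ this follows from (12). For smaller $d_a$, (9) gives $p_e\le1/2$ on $\partial a$. Summing over $G$ and using $q_ew_e\le2p_e$, we get
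$$cr_aZ_F(r)\le2\sum_lp_{al}Z_F(r-1_a-1_l).$$
Hence, if $r_a\ge1$,
$$\hat Z(r)\le C\max_{l\ne a}\hat Z(r-1_a-1_l).\tag{15}$$

There are three cases for $r'\neq r$.

* If $r'=r+1_a+1_b$, use Lemma 9.
* If $r'=r-1_a+1_b$, use (15) and then add $1_l+1_b$ by Lemma 9.
* If $r'=r-1_a-1_b$, use (15) at $a$. Unless $l=b$, use it again at $b$, obtaining a vertex $l'$, and then add $1_l+1_{l'}$.

For positivity we use Edmonds' description of the simple $b$-matching polytope [Sc, Chapter 33]. The convex hull of the edge sets with degrees at most $d$ is given by $0\le x\le1$, $x(\partial a)\le d_a$, and
$$x(E[U])+x(W)\le\lfloor m/2\rfloor,\qquad m=d(U)+|W|,$$
for every vertex set $U$ and every set $W$ of edges with exactly one end in $U$.

Take $x=(1-\theta/2)p$ on $E\setminus F$. The left side is at most $(1-\theta/2)m/2$, which suffices if $m\ge2/\theta$. If $2\le m<2/\theta$, it is at most $2K\eta m^2\le1$. If $m\le1$, it is zero.

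So some subset of $E\setminus F$ with degrees at most $d$ has at least $(1-\theta/2)M/2-L$ edges. Its total degree deficit is even and at most $\theta M$. Repeated use of Lemma 9 gives $\hat Z(d)>0$. The comparison just proved gives positivity for the other vectors. ∎

## 5. The local law

By Lemma 10, $d$-factors exist. Let $G$ be a random $d$-factor with probability proportional to $w(G)$.

A *state* is a pair $\sigma=(F,x)$ with $|F|\le L$ and $x\in\{0,1\}^F$, whose residual degrees
$$r_a(\sigma)=d_a-\sum_{e\in F\cap\partial a}x_e$$
are nonnegative. A vertex is *touched* if it meets $F$. Put $y_a=\sum_{e\in F\cap\partial a}(x_e-p_e)$. Two states are *adjacent* if they have the same $F$ and their residual vectors are at $\ell^1$ distance at most 2.

Let $\mathbb P(\sigma)$ be the probability that $G$ agrees with $x$ on $F$. Write $\sigma^{e,j}$ for the extension of $\sigma$ that sets $x_e=j$. An extension with a negative residual degree is given weight zero throughout. We have the exact identities
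$$\mathbb P(\sigma^{e,0})+\mathbb P(\sigma^{e,1})=\mathbb P(\sigma),\qquad\sum_{e\in\partial a\setminus F}\mathbb P(\sigma^{e,1})=r_a\mathbb P(\sigma).\tag{16}$$

### 5.1 An approximate solution

Our first approximation to $\mathbb P(\sigma)$ is
$$\Pi(\sigma)=\frac{\prod_a\mu_a(\text{the sample agrees with }x\text{ on }F\cap\partial a)}{\prod_{e\in F}p_e^{x_e}q_e^{1-x_e}}.$$
Both $\mathbb P(\sigma)$ and $\Pi(\sigma)$ contain the factor $\prod_{e\in F}w_e^{x_e}$. Up to a factor depending only on $F$, their ratio is
$$Z_F(r)\Big/\prod_a\mathsf e_{r_a}(\partial a\setminus F),\tag{17}$$
where the weights at $a$ are $\lambda_{a,e}$.

We now add a correction of order $1/M$. For $e=ab$ define
$$\nu_e=\frac{v_e}{s_as_b},\qquad\tau_a=\frac1{s_a}\sum_{f\in\partial a}v_f\nu_f,\qquad J=\mathsf S^{-1}-\mathsf Q^{-1}+\operatorname{diag}(\tau_a),$$
$$\kappa_e=\tfrac12(J_{aa}+J_{bb})+J_{ab}-\nu_e .$$
Let $\ell$ solve $(\mathsf Q\ell)_a=-\sum_{e\in\partial a}v_e(q_e-p_e)\kappa_e$, and put
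$$\omega_e=(q_e-p_e)\kappa_e+\ell_a+\ell_b,\qquad\text{so that}\quad\sum_{e\in\partial a}v_e\omega_e=0.\tag{18}$$
Note that $\mathsf S^{-1}-\mathsf Q^{-1}=\mathsf Q^{-1}\mathsf V\mathsf S^{-1}$. By (A1) and Lemma 7(b), all entries of $\nu,\tau,J,\kappa,\ell,\omega$ are $O(1/M)$.

Define $\Psi=\Pi e^\psi$, where
$$\psi(\sigma)=\tfrac12y^{\mathsf T}Jy+\ell\cdot y-\sum_{e=ab\in F}(\nu_ey_ay_b+v_e\kappa_e)+\sum_{\substack{\{e,f\}\subseteq F\\ e\ne f\text{ parallel}}}v_e\nu_f .$$
Then $\psi=O(|F|^2/M)$, and $\psi$ depends only on $(F,r)$. Put $h=\mathbb P/\Psi$. By (17), (8) and Lemma 10, $h$ is positive and depends only on $(F,r)$, and
$$h(\sigma)\le Ch(\sigma')\qquad\text{for adjacent states }\sigma,\sigma'.\tag{19}$$

**Lemma 11.** Let $\sigma=(F,x)$ be a state with $k:=|F|+1\le L$, and put $\delta=k^4\eta/M$. For every $e\notin F$ and every $a$ with $r_a\ge1$,
$$\Psi(\sigma^{e,0})+\Psi(\sigma^{e,1})=(1+O(\delta))\Psi(\sigma),\tag{20}$$
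$$\sum_{e\in\partial a\setminus F}\Psi(\sigma^{e,1})=(1+O(\delta))\,r_a\Psi(\sigma).\tag{21}$$

*Proof.* Let $e=ab\notin F$, and put $k_a=|F\cap\partial a|$. By (6), the conditional marginal of $e$ under $\mu_a$ is
$$\alpha_{a,e}=p_e-v_ez_{a,e},\qquad z_{a,e}=\frac{y_a+O(k_a^2\eta)}{s_a}.$$
The ratios $\pi_j=\Pi(\sigma^{e,j})/\Pi(\sigma)$ are
$$\pi_1=p_e(1-q_ez_{a,e})(1-q_ez_{b,e}),\qquad\pi_0=q_e(1+p_ez_{a,e})(1+p_ez_{b,e}).\tag{22}$$
Put $\zeta=j-p_e$, so that $\zeta^2=v_e+(q_e-p_e)\zeta$. Expanding the definition of $\psi$ gives
$$\psi(\sigma^{e,j})-\psi(\sigma)=-\nu_ey_ay_b+\zeta\big[\omega_e+\phi_a+\phi_b-\nu_e(y_a+y_b)-(q_e-p_e)m_e\big],\tag{23}$$
where
$$\phi_a=(Jy)_a-\sum_{f=al\in F}\nu_fy_l,\qquad m_e=\sum_{f\in F\text{ parallel to }e}\nu_f .$$
The bracket in (23) is $O(k/M)$, and the whole increment is $O(k^2/M)$.

From (22) and (9),
$$\pi_0+\pi_1=1+v_ez_{a,e}z_{b,e}=1+\nu_ey_ay_b+O(\delta),\qquad q_e\pi_1-p_e\pi_0=O(k^2\eta).$$
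Exponentiate (23) and sum with weights $\pi_j$. The terms $\nu_ey_ay_b$ cancel, which proves (20).

For (21), let $\psi_e$ denote the increment (23) with $j=1$. The left side of (21), divided by $r_a\Psi(\sigma)$, is
$$\sum_{e=ab\in\partial a\setminus F}\frac{\alpha_{a,e}}{r_a}(1-q_ez_{b,e})e^{\psi_e}.$$
The weights $\alpha_{a,e}/r_a$ sum to exactly 1. By (5) they equal $(p_e/d_a)(1+O(k\eta))$. By (A1), $\sum_e(p_e/d_a)|z_{b,e}|=O(k/M)$. So the expression equals
$$1+\frac1{d_a}\sum_{e=ab\in\partial a\setminus F}\Big(p_e\psi_e-\frac{v_ey_b}{s_b}\Big)+O(\delta).\tag{24}$$

If $b$ is untouched, then
$$p_e\psi_e=v_e\big[\omega_e+\phi_a+(Jy)_b-\nu_ey_a\big].$$
The edges from $a$ to touched vertices, which include $F\cap\partial a$, have total $p$-mass $O(k\eta d_a)$. We may therefore sum the last expression over all of $\partial a$, at a cost of $O(d_a\delta)$. By (18), this gives
$$\sum_{e\in\partial a\setminus F}p_e\psi_e=(\mathsf QJy)_a-\sum_{f=al\in F}\frac{v_fy_l}{s_l}-s_a\tau_ay_a+O(d_a\delta).$$
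By the definition of $J$,
$$(\mathsf QJy)_a=\sum_b\frac{v_{ab}y_b}{s_b}+s_a\tau_ay_a+\sum_bv_{ab}\tau_by_b .$$
The last sum is $O(d_ak\eta/M)$. Substituting in (24), all the main terms cancel. ∎

### 5.2 The approximate solution is accurate

**Proposition 12.** For every state with $|F|=k\le L/2$,
$$\mathbb P(\sigma)=\Pi(\sigma)\exp\big(\psi(\sigma)+O(k^5\eta/M)\big).$$
In particular,
$$\mathbb P(e\in G)-p_e=v_e\big(\omega_e+O(\eta/M)\big).\tag{25}$$

*Proof.* Define two random moves from a state $\sigma$.

* To *reveal* $e\notin F$, move to $\sigma^{e,0}$ or $\sigma^{e,1}$, with probability proportional to $\Psi$.
* To *draw at* $a$, where $r_a\ge1$, move to one of the states $\sigma^{e,1}$ with $e\in\partial a\setminus F$, with probability proportional to $\Psi$.

By (16) and Lemma 11, either move satisfies
$$h(\sigma)=\big(1+O((|F|+1)^4\eta/M)\big)\,\mathbb E\,h(\text{new state}).\tag{26}$$
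The possible outcomes of a reveal are adjacent. So (19) and (26) show that extending a state by one edge changes $h$ by at most a constant factor.

By (5), (22) and (23), a reveal of $e$ gives 0 with probability at least $q_e/2$. A draw at $a$ selects a given edge $e=al$, with $l$ untouched, with probability at least $p_e/(2d_a)$.

We couple moves from two adjacent states $\sigma,\sigma'$. Residual sums are even, so, up to exchanging the states, there are three cases. Each case defines one *round*.

*Case 0: $r(\sigma)=r(\sigma')$.* Do nothing. We say that the states have *merged*. Their values of $h$ are equal.

*Case 1: $r(\sigma)-r(\sigma')=1_a-1_b$ with $a\ne b$.* Draw at $a$ in $\sigma$, obtaining $e=al$. Draw at $b$ in $\sigma'$, obtaining $f=bl'$. If $e=f$, the difference is unchanged. Otherwise reveal $f$ in the first state and, independently, $e$ in the second. If the revealed values are $x_f$ and $x'_e$, the new difference is
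$$\big[1_a-(1-x'_e)(1_a+1_l)\big]-\big[1_b-(1-x_f)(1_b+1_{l'})\big].$$
Each bracket has norm 1, so the new states are adjacent. They merge if $l=l'$ and both revealed values are 0.

In (A2), discard the edges with $q_e<1/(4K)$ and the touched vertices $l$. This reduces the sum by at most $1/(2K)+2KL\eta$, leaving at least $1/(4K)$. We can therefore couple the two draws so that, with probability at least $1/(8K)$, we have $l=l'$ and $q_e,q_f\ge1/(4K)$. The states then merge with probability at least $c$.

*Case 2: $r(\sigma)-r(\sigma')=1_a+1_b$.* Draw at $a$ in $\sigma$, obtaining $e=al$, and reveal $e$ in $\sigma'$. If the revealed value is 1, the difference is unchanged. If it is 0, the difference becomes $1_b-1_l$, which is Case 0 or Case 1. This has probability at least
$$\sum_{l\text{ untouched}}\frac{v_{al}}{4d_a}\ge c.$$

Now start from adjacent states with $|F|\le k$, where $1\le k\le L-4$, and run two rounds. The resulting states $\Sigma,\Sigma'$ are adjacent, prescribe at most $k+4$ edges, and have merged with probability at least $c$. Each move has its stated law given the joint past. So (26) gives
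$$\frac{h(\sigma)}{h(\sigma')}=\big(1+O(k^4\eta/M)\big)\frac{\mathbb Eh(\Sigma)}{\mathbb Eh(\Sigma')}.$$
Moreover, $h(\Sigma')$ is always within a constant factor of $h(\sigma')$. The merging event therefore carries at least a fixed fraction $c_1=c_1(K)\in(0,1)$ of $\mathbb Eh(\Sigma')$.

Let $\mathcal R_k$ be the maximum of $h(\sigma)/h(\sigma')-1$ over adjacent states with $|F|\le k$. We have shown that
$$\mathbb Eh(\Sigma)\le\big(1+(1-c_1)\mathcal R_{k+4}\big)\,\mathbb Eh(\Sigma').$$
Since $\mathcal R_L\le C$ by (19), it follows that
$$\mathcal R_k\le(1-c_1)\mathcal R_{k+4}+Ck^4\eta/M .$$
Choose $C_0$ so that $(1-c_1)^{L/8}\le M^{-2}$. Iterating gives $\mathcal R_k=O(k^4\eta/M)$ for $1\le k\le L/2$.

Apply (26) once more to a reveal. Prescribing the $j$th edge changes $\log h$ by $O(j^4\eta/M)$. Since $h=1$ at the empty state, the first assertion follows.

For $F=\{e\}$, we have $\Pi=p_e^{x_e}q_e^{1-x_e}$, and (23) gives $\psi=(x_e-p_e)\omega_e$. Use $x_e=1$ if $p_e\le1/2$, and $x_e=0$ otherwise. Since $\min(p_e,q_e)\le2v_e$, this gives (25). ∎

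## 6. Interpolation and proof of Theorem 8

Put $\Theta(p)=\log\Lambda(p)-\mathcal C(p)$.

**Lemma 13.** Let $p^0,p^1$ be interior $K$-admissible fractional $d$-factors of two loopless multigraphs on the same vertex set. Then $\Theta(p^0)=\Theta(p^1)+O(\eta)$.

*Proof.* Work on the disjoint union of the two edge sets, extending each vector by zero. For $0<t<1$, the vector $p=(1-t)p^0+tp^1$ is interior. It is $2K$-admissible, because $p(1-p)$ is concave. Dots denote derivatives in $t$. Note that $\sum_e|\dot p_e|\le M$ and $\sum_{e\in\partial a}\dot p_e=0$.

Let $\vartheta_{a,e}=\frac{d}{dt}\log\lambda_{a,e}$. Differentiating (10) gives
$$\frac d{dt}\log\Lambda=\sum_{e=ab}\big(\mathbb P(e\in G)-p_e\big)\Big(\vartheta_{a,e}+\vartheta_{b,e}-\frac{\dot p_e}{v_e}\Big).\tag{27}$$
Adding a constant to all $\vartheta_{a,e}$ at one vertex does not change (27). We may thus assume that $\sum_{e\in\partial a}v_e\vartheta_{a,e}=0$. Differentiating the marginals of $\mu_a$ gives
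$$\dot p_e=\sum_{f\in\partial a\setminus\{e\}}\chi_{ef}(\vartheta_{a,e}-\vartheta_{a,f}).\tag{28}$$
By Lemma 5 and this normalization,
$$|\dot p_e-v_e\vartheta_{a,e}|\le\frac{v_e^2}{s_a}|\vartheta_{a,e}|+C\eta\frac{v_e}{s_a}\sum_{f\in\partial a}v_f|\vartheta_{a,f}|.$$
Sum over $e\in\partial a$ and use (9). Since $\eta$ is small, we obtain
$$\sum_{e\in\partial a}|\dot p_e-v_e\vartheta_{a,e}|\le C\eta\sum_{e\in\partial a}|\dot p_e|.$$
Substituting this and (25) in (27) gives
$$\frac d{dt}\log\Lambda=\sum_e\omega_e\dot p_e+O(\eta)=\sum_e\kappa_e\dot v_e+O(\eta).$$
In the last step, the terms $\ell_a+\ell_b$ vanish because the degrees are constant.

On the other hand, $\log\det(I+N)=\log\det\mathsf Q-\sum_a\log s_a$, and $\mathsf Q=\sum_{e=ab}v_e(1_a+1_b)(1_a+1_b)^{\mathsf T}$. Hence
$$\frac{\partial\mathcal C}{\partial v_e}=\tfrac12(1_a+1_b)^{\mathsf T}(\mathsf S^{-1}-\mathsf Q^{-1})(1_a+1_b)-\nu_e+\tfrac12(\tau_a+\tau_b)=\kappa_e .$$
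Thus $\dot\Theta=O(\eta)$ on $(0,1)$.

It remains to check continuity at the endpoints, which is clear for $\mathcal C$. By Lemma 5, the weights $\lambda_{a,e}$ of vanishing edges tend to zero, and the other weights stay in a compact subset of $(0,\infty)$. By uniqueness of the conditional Poisson law with given marginals, each $\mu_a$ converges to its endpoint law. By (11), the terms of (10) that use a vanishing edge tend to zero. So $\Lambda$ is continuous too. ∎

*Proof of Theorem 8.* Replace each edge $e$ by $k$ parallel edges of value $p_e/k$, and call the result $p^{(k)}$. This preserves every $p_{ab}$ and does not decrease $v_{ab}$. So $p^{(k)}$ is $K$-admissible, and
$$\Theta(p)=\Theta(p^{(k)})+O(\eta)\quad\text{uniformly in }k.\tag{29}$$

Next replace each vertex $a$ by $d_a$ half-edges. For half-edges $i$ at $a$ and $j$ at $b$, put $\hat p_{ij}=p_{ab}/(d_ad_b)$. This is a symmetric stochastic $M\times M$ matrix with zero diagonal. Let $\operatorname{haf}\hat p$ be the sum, over perfect matchings of the half-edges, of the product of the corresponding entries.

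Let $k\to\infty$ with $p$ fixed. By Lemma 5, $\lambda_{a,e}\sim p_e^{(k)}$, so
$$\mu_a(S)\sim\frac{d_a!}{d_a^{d_a}}\prod_{e\in S}p^{(k)}_e$$
uniformly in $S$. Also $\prod_eq_e^{(k)}\to e^{-M/2}$. Therefore
$$\Lambda(p^{(k)})\to e^{M/2}\prod_a\frac{d_a!}{d_a^{d_a}}\sum_{(m_{ab})}\prod_{a<b}\frac{p_{ab}^{m_{ab}}}{m_{ab}!}=e^{M/2}\operatorname{haf}\hat p.$$
The sum is over loopless multigraphs with degrees $d$. The equality holds because each such multigraph arises from $\prod_a d_a!/\prod_{a<b} m_{ab}!$ matchings of half-edges.

The matrix $N$ tends to $(p_{ab}/\sqrt{d_ad_b})$, which has the same nonzero eigenvalues as $\hat p$. The second term of $\mathcal C$ tends to zero. So (29) gives
$$\Theta(p)=\frac M2+\log\operatorname{haf}\hat p+\frac12\log\det(I+\hat p)+O(\eta).\tag{30}$$

Now regard $\hat p$ as an interior fractional factor of its support graph, which has $M$ vertices, with all prescribed degrees equal to 1. It is $2K$-admissible, and its own half-edge matrix is again $\hat p$. Applying (30) to it gives $\Theta(p)=\Theta(\hat p)+O(\eta)$. By Lemma 13, $\Theta(\hat p)=\Theta(p^*)+O(1/M)$, where $p^*\equiv1/(M-1)$ on the complete graph with $M$ vertices.

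Finally, by Stirling's formula,
$$\Lambda(p^*)=\frac{(M-1)!!}{(M-1)^{M/2}}\Big(1-\frac1{M-1}\Big)^{-M(M-2)/2}=\sqrt2\,e^{1/4}\big(1+O(1/M)\big).$$
For $p^*$, the matrix $N$ has eigenvalues 1 and $-1/(M-1)$, the latter with multiplicity $M-1$. So $\mathcal C(p^*)=-\frac12\log2+\frac14+O(1/M)$. Hence $\Theta(p^*)=\log2+O(1/M)$. ∎

## 7. Proof of Theorem 3

Let $H$ be simple, and let $\tilde p$ be the given admissible factor. Tildes mark the quantities derived from it. We need an admissible $p$ for which the law in Section 5 is uniform. Put $o_e=d_ad_b/M$ for $e=ab$, so that $\sum_{e\in\partial a}o_e\le d_a$.

**Lemma 14.** For each $\rho\in[-1,1]^E$ there is a unique $u\in\mathbb R^n$ such that
$$p_e/q_e=o_e\exp(\rho_e+u_a+u_b)\qquad(e=ab)\tag{31}$$
defines a fractional $d$-factor $p=p(\rho)$. The vector $u$ depends smoothly on $\rho$, and $\|u\|_\infty=O(1)$. The factor $p$ is $K'$-admissible for some $K'=K'(K)$.

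*Proof.* For arbitrary $u$, define $p$ by (31), and put
$$\Phi(u)=\sum_e\Big(\tilde p_e\log\frac{\tilde p_e}{p_e}+\tilde q_e\log\frac{\tilde q_e}{q_e}\Big).$$
Its gradient is the degree vector of $p$ minus $d$. Its Hessian is $\sum_ev_e(1_a+1_b)(1_a+1_b)^{\mathsf T}$. By (A1),
$$\Phi(0)\le\sum_e\big(\tilde p_e(1+\log K)+3o_e\big)=O(M).$$

*Existence and an $\ell^1$ bound.* Every summand of $\Phi$ is nonnegative. If $\tilde v_e>0$, the summand equals $\log(\tilde q_e+\tilde p_ee^z)-\tilde p_ez$, where
$$z=u_a+u_b+\rho_e+\log(o_e/\tilde p_e)+\log\tilde q_e .$$
This convex function of $z$ has its minimum 0 at $z=0$, and its second derivative is at least $\tilde v_e/3$ on $[-1,1]$. So it is at least $\tilde v_e(|z|-1)/3$. Since $t|\log t|$ is bounded on $(0,K]$,
$$\sum_e\tilde v_e\big(|\log(o_e/\tilde p_e)|+|\log\tilde q_e|\big)=O(M).$$
Apply Lemma 7(c) to $A=\{u>t\}$ and $B=\{u<-t\}$, and integrate over $t>0$. This gives
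$$\sum_{e=ab}\tilde v_e|u_a+u_b|\ge c\sum_ad_a|u_a|.\tag{32}$$
Thus $\Phi(u)\ge c\sum_a d_a|u_a|-CM$. Inequality (32) also shows that the Hessian is positive definite. So $\Phi$ has a unique critical point, which is its minimizer. This point depends smoothly on $\rho$ and satisfies $\sum_ad_a|u_a|=O(M)$.

*A uniform bound.* By the $\ell^1$ bound and (A1), there is $R=O(1)$ such that, for each $a$, the edges $al$ with $u_l<-R$ have $\tilde p$-mass at most $d_a/(10K)$.

Put $A=30K$, and suppose that $u_a\ge R+1+\log(KA)$. On all other edges at $a$ we have $p_e/q_e\ge A\tilde p_e$, so
$$p_e-\tilde p_e\ge\frac{\tilde p_e(A\tilde q_e-1)}{1+A\tilde p_e}\ge\frac{\tilde v_e}4-\frac{3\tilde p_e}A.$$
To check the last inequality, note that the fraction is at least $\tilde v_e/4$ if $A\tilde q_e\ge2$. Otherwise $\tilde p_e\ge1/2$, the fraction is at least $-2\tilde p_e/A$, and $\tilde v_e\le2\tilde p_e/A$.

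On the exceptional edges, $p_e-\tilde p_e\ge\tilde v_e/4-5\tilde p_e/4$. Summing over $\partial a$ gives
$$0\ge d_a\Big(\frac1{4K}-\frac1{10K}-\frac1{8K}\Big)>0,$$
a contradiction. So $\max_a u_a\le C$. Then $d_a\le\sum_{e\in\partial a}p_e/q_e\le Ce^{u_a}d_a$, so $\min_a u_a\ge-C$.

*Admissibility.* Condition (A1) is now immediate. Each vertex $a$ meets at most $d_a/(4K)$ edges with $o_e>4K$. Discarding these edges reduces the sum in (A2) for $\tilde p$ by at most $1/(2K)$. On every other edge, $v_e\ge co_e\ge c\tilde v_e/K$. This proves (A2) for $p$. ∎

*Proof of Theorem 3(a).* Compute $w$ from $p(\rho)$ by (11). The map
$$\rho\mapsto\big(-\log(w_eq_e/p_e)\big)_{e\in E}$$
is continuous on $[-1,1]^E$, and its entries are $O(\eta)$. By Brouwer's theorem it has a fixed point $\rho$. For $p=p(\rho)$ we have
$$w_e=x_ax_b,\qquad p_e/q_e=x_ax_b(1+O(\eta)),\qquad x_a=\frac{d_ae^{u_a}}{\sqrt M}.\tag{33}$$
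So every $d$-factor has the same weight $\prod_ax_a^{d_a}$. From the definition of $\mathcal B$,
$$-\mathcal B(p)=\sum_ep_e\log w_e-\sum_a\log\mathsf e_{d_a}(\partial a)-\sum_e\log q_e .$$
Since $\sum_ep_e\log w_e=\sum_ad_a\log x_a$, every summand of (10) equals $e^{-\mathcal B(p)}$. The number of $d$-factors is therefore $\Lambda(p)e^{\mathcal B(p)}$, and Theorem 8 gives the formula.

It remains to identify $p$ as the maximizer. Along any line of interior fractional factors, $\dot{\mathcal B}=-\sum_e\dot p_e\log w_e$. This vanishes at our $p$, by (33). With the notation of (28),
$$\ddot{\mathcal B}=\sum_a\sum_{e\in\partial a}\Big(\frac{\dot p_e^2}{2v_e}-\dot p_e\vartheta_{a,e}\Big).$$
By (28) and Cauchy–Schwarz,
$$\sum_{e\in\partial a}\frac{\dot p_e^2}{v_e}\le\sum_{e\in\partial a}\sum_{f\in\partial a\setminus\{e\}}\chi_{ef}(\vartheta_{a,e}-\vartheta_{a,f})^2=2\sum_{e\in\partial a}\dot p_e\vartheta_{a,e}.$$
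Since $|\partial a|\ge3$ by (9), equality forces $\vartheta_{a,e}$ to be constant in $e$, and hence $\dot p=0$ on $\partial a$. So $\mathcal B$ is strictly concave, and $p$ is its unique maximizer. ∎

*Proof of Theorem 3(b).* By Lemma 14, $p^\beta=p(0)$ exists and is unique. Differentiating the degree equations along $p(t\rho)$ gives
$$(\mathsf Q\dot u)_a=-\sum_{e\in\partial a}v_e\rho_e=O(\eta d_a).$$
Lemma 7(b) gives $\|\dot u\|_\infty=O(\eta)$. Hence $p_e=p^\beta_e(1+O(\eta))$ and $q_e=(1-p_e^\beta)(1+O(\eta))$.

If some $\deg_Y(a)$ exceeds $d_a$, both sides of the claimed formula vanish. Otherwise Proposition 12 gives $\mathbb P(\sigma)=\Pi(\sigma)e^{O(k^2\eta)}$ for the corresponding state. Evaluate each factor $\mu_a$ in $\Pi$ one edge at a time, using (5). This gives the formula. The estimate for a single edge follows from (25). ∎

## 8. The complete graph

*Proof of Theorem 1.* It suffices to construct an admissible fractional factor with $K=K(\varepsilon)$.

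Among sets $S$ of size $k$, the quantity $(1+\varepsilon)d(S)-\sum_{i\notin S}\min(d_i,k)$ is largest for $S=[k]$. So (1) implies
$$(1+\varepsilon)d(S)\le d(T)+|S|(n-1-|T|)\qquad\text{for disjoint }S,T.\tag{34}$$

Put $\gamma=\varepsilon/20$ and $\beta=\varepsilon^2/20$, and assume $\eta\le\beta/2$. Call the vertex $i$ *light* if $i>\Delta$. Light vertices have degree at most $D_\Delta/\Delta\le M/\Delta$. By (2), their total volume is at least $\varepsilon M$.

Put $p^0_{ij}=\gamma d_id_j/M$ if $i\ne j$ and at least one of $i,j$ is light, and $p^0_{ij}=0$ otherwise. Then $p^0_{ij}\le\gamma$. The remaining degrees $d'_i=d_i-\sum_jp^0_{ij}$ lie in $[(1-\gamma)d_i,d_i]$. We claim that there is a symmetric nonnegative matrix $p^1$ with row sums $d'$ and entries at most
$$c_{ij}=\min\Big(1-2\gamma,\ \frac{4d_id_j}{\beta M}\Big)\quad(i\ne j),\qquad c_{ii}=0.$$

Write $c(A,B)=\sum_{i\in A,j\in B}c_{ij}$. By max-flow min-cut and symmetrization, the claim can fail only if
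$$d'(S)>d'(T)+c(S,T^c)\tag{35}$$
for some vertex sets $S,T$. Since $c$ is symmetric, replacing $S,T$ by $S\setminus T,T\setminus S$ preserves (35). So does deleting from $S$ any $i$ with $c(\{i\},T^c)\ge d'_i$. We may therefore assume that $S$ is nonempty and disjoint from $T$, and that
$$c(\{i\},T^c)<d_i\quad(i\in S),\qquad d(S)>(1-\gamma)d(T)+c(S,T^c).\tag{36}$$

Choose $i_0\in S$ of least degree. Put $W=\{j\notin T:4d_{i_0}d_j<\beta M\}$ and $T'=T\cup W$. For $j\in W\setminus\{i_0\}$ we have $c_{i_0j}\ge2d_{i_0}d_j/(\beta M)$. So (36) gives $d(W)\le\beta M/2+\Delta\le\beta M$. Also $c_{ij}=1-2\gamma$ whenever $i\in S$, $j\notin T'$ and $i\ne j$.

By (36), the complement of $T'$ has at most $(1+3\gamma)\Delta+1$ vertices. Its volume is therefore at most $(1+3\gamma)D_\Delta+\Delta$. By (2),
$$d(T)\ge(\varepsilon-3\gamma-\eta-\beta)M\ge\tfrac23\varepsilon M.$$
Hence $d(S)\ge\varepsilon M/2$.

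On the other hand, apply (34) to $S\setminus W$ and $T'$, and then use (36). This gives
$$(1+\varepsilon)(d(S)-\beta M)\le\beta M+d(T)+\frac{c(S,T^c)}{1-2\gamma}\le\beta M+(1+3\gamma)d(S).$$
So $(\varepsilon-3\gamma)d(S)\le3\beta M$, contradicting $d(S)\ge\varepsilon M/2$. This proves the claim.

The fractional $d$-factor $p^0+p^1$ satisfies (A1) with constant $1+4/\beta$, and its entries are at most $1-\gamma$. Thus $v_{al}\ge\gamma^2d_ad_l/M$ for every light $l\ne a$. The sum in (A2) is therefore at least $\gamma^2(\varepsilon-2\eta)$. Theorem 3 now applies. ∎

*Proof of Corollary 2.* Eventually $D_\Delta\le M/4$ and $\eta\le1/40$. Then (2) holds with $\varepsilon=1/2$. So does (1), as the following three cases show.

* If $k\le\Delta$, the light vertices contribute at least $(M-D_\Delta)\min(1,k\Delta/D_\Delta)\ge3D_k$ to the right side.
* If $\Delta<k\le\frac32\Delta+1$, then $D_k\le\frac32D_\Delta+\Delta\le\frac25M$, and the right side is at least $M-D_k$.
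* If $k>\frac32\Delta+1$, then $k(k-1)\ge\frac32k\Delta\ge\frac32D_k$.

It remains to evaluate the constant in (3). In (33), $x_a$ is within a constant factor of $d_a/\sqrt M$. For light $l$ we have $d_ad_l\le D_\Delta=o(M)$, so $v_{al}\sim p_{al}\sim x_ax_l$ uniformly for $a\ne l$. By (A1), the non-light vertices contribute $o(d_a)$ to the degree of $a$. Hence
$$s_a\sim d_a\sim x_aX\quad\text{uniformly in }a,\qquad X=\sum_{l\text{ light}}x_l.$$
Summing over light $a$ gives $X^2\sim M$.

So $N_{ab}\sim\sqrt{d_ad_b}/M$ whenever $a\ne b$ and one of $a,b$ is light. For all pairs, $N_{ab}=O(\sqrt{d_ad_b}/M)$. It follows that $\operatorname{tr}N^2\to1$. The eigenvalues of $N$ other than 1 thus have sum of squares $o(1)$, and their sum is $-1$ because $\operatorname{tr}N=0$. Hence $\det(I+N)\to2/e$, and (3) gives the constant $\sqrt2\,e^{1/4}$.

Finally, suppose that $\Delta=o(n)$ and $d_i\le C(M/n)(n/i)^\alpha$, where $\alpha=1/(\gamma-1)<1$. Then $D_\Delta/M=O((\Delta/n)^{1-\alpha})$ and $\Delta/M=O(n^{\alpha-1})$, while $\log M\le2\log n$. So both hypotheses hold. ∎
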